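# Instanton homology and Donaldson invariants are computable

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1 Brief history

Donaldson's polynomial invariants [Do90] count anti-self-dual connections on a closed 4-manifold. Floer's instanton homology [Fl] comes from a complex generated by perturbed flat connections on a 3-manifold $Y$, whose differential counts instantons on $\mathbb R\times Y$. Both attach discrete data to a manifold that is itself given by finite data. Their definitions, however, require all the solutions of a nonlinear equation with generic coefficients.

Atiyah suggested replacing the gauge theory by a Lagrangian intersection problem attached to a Heegaard splitting. Manolescu and Woodward [MW] constructed a group $HSI(Y)$ in this way. With the aim of computing it, Cazassus [Ca] proved a Künneth formula and a surgery triangle, and determined it for some plumbings and for double covers branched over quasi-alternating links. An exact triangle determines its third term only when its maps are known, and this limits such computations on both sides of Atiyah's proposal. The underlying question is whether instanton invariants can be computed for every manifold.

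### 1.2 Panorama of known computations

**Heegaard Floer theory.** Sarkar and Wang [SW] gave an algorithm for $\widehat{HF}$. Manolescu, Ozsváth and Thurston [MOT] treated the other versions and the 4-manifold invariants, modulo 2.

**Instanton homology.** Computations cover special families, such as Brieskorn spheres [FS90], almost-rational plumbings [ABDS] and various surgeries on knots [LY22, GM]. The conjecture of Kronheimer and Mrowka [KM10] would give the rank of the framed group $I^\sharp(Y)$ from $\widehat{HF}(Y)$. It would not give the integral groups, because the two theories have different torsion [LY24].

**Symplectic versions.** Daemi, Fukaya and Lipyanskiy [DFL] identified $I^\sharp(Y)$ with the symplectic instanton homology of Wehrheim and Woodward [WW]. See [Wu] for the cobordism maps. The symplectic side still counts solutions of a nonlinear equation.

**Donaldson invariants.** They are known for many families. Work on Witten's conjecture [FL] relates them to Seiberg–Witten invariants under additional hypotheses, including simple type.

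**Rigorous numerics.** Certifying an approximate solution by a contraction argument is a standard technique [NPW]. It has been used to compute generators and relative indices of Morse–Floer complexes for semilinear equations [BGLV]. Lin and Lipnowski [LL] use verified spectral bounds to compute monopole Floer homology in examples.

To my knowledge, no general algorithm was known for instanton homology, over any coefficient ring, or for Donaldson invariants.

### 1.3 Results of this paper

**Statement of the main results.** Manifolds are closed, connected, oriented, and given by combinatorial triangulations. Classes are given by simplicial cycles or cocycles.

**Theorem 1.1.** *There is an algorithm with the following input and output. The input is a 3-manifold $Y$ and a class $w\in H^2(Y;\mathbb Z)$, such that either $Y$ is an integer homology sphere or $w$ is odd on some class in $H_2(Y;\mathbb Z)$. The output is Floer's instanton homology $I_*(Y,w)$, with integer coefficients and with its $\mathbb Z/8$-grading (a relative grading in the second case).*

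**Theorem 1.2.** *There is an algorithm with the following input and output. The input is a 4-manifold $X$ with $b^+(X)\ge2$, a homology orientation, a class $w\in H^2(X;\mathbb Z)$, and a monomial $z$ in the point class and classes of $H_2(X;\mathbb Z)$. The output is the Donaldson invariant $D^w_X(z)\in\mathbb Q$.*

Neither simple connectivity nor simple type is assumed. The proofs give no bound on the running time.

**Applications.**

**Corollary 1.3.** *The following can be computed:*

1. *the framed instanton homology $I^\sharp(Y,w;\mathbb Z)$, for every $Y$ and $w$;*
2. *the symplectic instanton homology of Wehrheim and Woodward, for every $Y$;*
3. *the dimension of $KHI(K)$, for every knot $K\subset S^3$.*

*In particular, it is decidable whether $Y$ is an instanton L-space in a given characteristic.*

*Proof.* The group $I^\sharp(Y,w)$ consists of four consecutive degrees of $I_*(Y\#T^3,w+w_0)$, with $w_0$ dual to a circle factor [Sc]. Item 2 follows from item 1 by [DFL]. Finally, $2\dim KHI(K)$ is the rank of the instanton homology of an explicit closure of the knot exterior, with a class $w$ as in Theorem 1.1 [KM10, §7]. ∎

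**Idea of the proofs.** A nondegenerate solution can be found by searching through approximate solutions. The difficulty is to know when all solutions have been found. The usual compactness proofs argue by contradiction, and give no bound on how concentrated an instanton, or how long a trajectory, can be.

We describe solutions together with their bubbled limits by an explicit list of closed conditions in a product of compact sets. If such a system has no solution, a finite computation shows this. The usual dimension counts then guarantee that a search for the missing bounds terminates. A separate argument removes the need to exhibit a generic metric or perturbation.

Section 2 contains that argument. Section 3 certifies individual solutions and their signs, and Section 4 certifies that a list of solutions is complete. The theorems are proved in Sections 5 and 6.

## 2. Computing with generic data

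We recall some computable analysis, for which see [We, DM].

### 2.1 Effective compactness

A *computable metric space* has a dense sequence of *basic points* with computable mutual distances. A *name* of a point $x$ is a sequence of basic points with $d(q_n,x)<2^{-n}$. A map is *computable* if a program turns names into names.

A condition is *semi-decidable* if a program halts exactly when it holds. It then defines an *effectively open* set, whose complement is *effectively closed*. Strict inequalities between computable functions are open conditions. An implication from an open condition to a closed one is closed. So is the conjunction of a computable list of closed conditions.

A compact set is *effectively compact* if its finite covers by basic balls can be enumerated. We use three standard facts.

* Effective compactness is preserved by computable countable products, effectively closed subsets and computable images.
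* It is semi-decidable whether given effectively open sets cover an effectively compact set. In particular its emptiness is semi-decidable.
* The following are effectively compact: a Hölder or Lipschitz ball of functions on a closed Euclidean ball, in the uniform topology; a ball of $L^2_1$, in the $L^2_{\rm loc}$ topology; and the positive measures of mass at most $\kappa$ on a manifold, in the vague topology.

Each of these examples is cut out of a product of intervals by closed conditions. The coordinates are values at a dense set of points, or pairings with test functions.

### 2.2 Generic parameters

**Lemma 2.1.** *Let $\Omega$ be a non-empty effectively open set, and let $\Omega^{\rm reg}\subset\Omega$ be any dense subset. Suppose that a program, given any name of any point of $\Omega^{\rm reg}$, halts with a correct answer to a question that does not involve this point. Then a correct answer can be computed without being given such a name.*

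*Proof.* The eventually constant names of basic points of $\Omega$ can be enumerated. Run the program on all of them in parallel.

A halting run reads only finitely many terms $q_0,\dots,q_k$. These terms begin a name of every point of the open set $\Omega\cap\bigcap_{j\le k}B(q_j,2^{-j})$. When this set is non-empty, it contains both a basic point and a point of $\Omega^{\rm reg}$. So one of our runs halts, and every run that halts gives a correct answer. ∎

From now on, "computable" means computable from the input and a name of a regular parameter. We never need to verify that the parameter is regular.

### 2.3 Smooth models and constants

A combinatorial manifold of dimension at most four has a smoothing, unique up to diffeomorphism. By the Nash–Tognoli theorem, this smoothing is diffeomorphic to a compact nonsingular real algebraic set. By secant approximation, some subdivision has a simplexwise linear map to the ambient space whose composition with the nearest-point projection is a smooth triangulation. For a fixed subdivision and a fixed format of the equations, this is a first-order statement about real numbers. Tarski's theorem therefore lets us find such a model, with algebraic coefficients, by search.

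Rational polynomials and a fixed countable family of cut-off functions give dense sequences of *basic* smooth sections and maps. A smooth object is *computable* if all its derivatives are. Auxiliary objects are found by enumeration, with homological conditions checked by simplicial approximation. This applies to bundles with given Chern classes, and to embedded surfaces in general position in given homology classes.

We use the Sobolev, $L^p$ and Schauder estimates and Uhlenbeck's gauge fixing on a Euclidean ball or annulus, for metrics close to the flat one. They involve finitely many universal constants, and rational bounds for these are fixed as part of the program. The other elliptic constants follow by rescaling, differentiation and partitions of unity, so they are computable. Also, a uniform name of a function and a bound on its $C^{k+1}$ norm give a $C^k$ name, by mollification.

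## 3. Certified solutions

This section shows how a finite computation proves the existence and local uniqueness of a solution, and finds its sign.

### 3.1 The equations

Let $Z$ be a closed 4-manifold $X$ or a cylinder $\mathbb R\times Y$. A *slab* is a set $J\times Y$ with $J$ an interval. When $Z=X$, the only slab is $X$.

Let $E$ be a Hermitian bundle of rank two with $c_1(E)=w$. All connections induce a fixed connection on $\det E$, gauge transformations have determinant one, and $F_A$ is the trace-free curvature. Norms are taken with a fixed reference connection, translation invariant on the cylinder. Hölder norms are suprema over all of $Z$.

On $Y$ we use the perturbed Chern–Simons functional
$$\mathcal L=CS+\sum_i\pi_if_i,$$
normalized to have period one. The $f_i$ are cylinder functions with basic defining data, forming a dense family as in [KM11, §3.2]. The gradient of $\mathcal L$ is a multiple of $*(F_A+V(A))$, where $V=\sum\pi_iV_i$.

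Each $V_i$ is an explicit smooth expression in parallel transports along arcs. On the cylinder it is applied slice by slice. By differentiating the parallel transport equation, as in [KM11, §3.2], we compute a number $c_i\geq1$ bounding:

* $\sup|V_i(A)|$, and the norms of $dV_i$ on $L^2$, $L^4$ and $L^8$, for all $A$;
* the norms of $V_i$, $dV_i$ and $d^2V_i$ on the ball of radius $i$ in $C^{k,1/2}([0,1]\times Y)$, for $k\le i$.

The parameter $\pi$ lies in the Banach space with norm $\sum c_i|\pi_i|$. Then $V$ is computable on continuous connections, and it obeys computable bounds of the kinds just listed. On $X$ we put $V=0$.

The equation and its energy density are
$$(F_A+V(A))^+=0,\qquad e_A=\frac1{8\pi^2}|F_A+V(A)|^2. \tag{1}$$
A solution on the cylinder, with slices $A_t$, satisfies
$$\int_{[s,t]\times Y}e_A=\mathcal L(A_s)-\mathcal L(A_t).\tag{2}$$

Let $D_A$ be the linearization of (1) together with $d_A^*$. On $Y$ the corresponding operator is the self-adjoint extended Hessian
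$$K_A(\xi,a)=\big(d_A^*a,\ d_A\xi+*d_Aa+*dV_A(a)\big).$$
With the usual identifications, $D_A=\partial_t+K_{A_t}$ in temporal gauge.

### 3.2 Linear operators

A *bordering* of an operator $D\colon H\to H'$ is an operator $\widetilde D\colon H\oplus\mathbb R^a\to H'\oplus\mathbb R^b$ with upper left block $D$. We require its added columns to be computable smooth sections with compact support. We require its added rows to be computable functionals on $C^0(N)$, for a compact slab $N$. The bordering is *smooth* if its rows are pairings with computable smooth sections of compact support.

An invertible bordering shows that $\operatorname{ind}D=b-a$, and it determines an orientation of $\det D$.

**Lemma 3.1.** *Let $D$ be $K_A$ or $D_A$, with $A$ computable and smooth. On the cylinder we allow the addition of a computable scalar function of $t$, and we assume that $D=\partial_t+K_\pm$ on the ends, with $K_\pm$ constant and invertible.*

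*(a) Invertibility of a bordering is semi-decidable. When it holds, one can compute a bound for the inverse as a map $C^{1,1/2}\to C^{2,1/2}$. The same is true of $\Delta_A=d_A^*d_A$, with $C^{3,1/2}$ in place of $C^{2,1/2}$, provided the ends of $A$ are irreducible.*

*(b) One can find an invertible smooth bordering, and hence compute the index.*

*(c) Given invertible borderings of $D_A$ and $D_{A'}$, with $A-A'$ compactly supported, one can decide whether their orientations agree along the segment from $A$ to $A'$.*

*Proof.* We first treat smooth borderings. Norms include the finite-dimensional components.

*Bounds in $L^2$.* Choose a compact slab $N$ that contains, with a margin of one, the support of the border and the region where $D$ is not constant. There is a computable $C$ with
$$\|x\|_{L^2_1}\le C\big(\|\widetilde Dx\|_{L^2}+\|x\|_{L^2(N)}\big).\tag{3}$$
On a closed manifold this is the elliptic estimate. On the cylinder we also cut $x$ off to each end and use $\|(\partial_t+K_\pm)y\|\ge\lambda\|y\|$. The spectral gap $\lambda$ is supplied by the closed case. The constant $C$ does not depend on the length of $N$.

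For rational $c\in(0,1)$ consider the set
$$\{x:\ \|x\|_{L^2(N)}=1,\quad \|x\|_{L^2_1}\le2C,\quad \|\widetilde Dx\|_{L^2}\le c\}.$$
The last condition says that $|\langle x,\widetilde D^*y\rangle|\le c\|y\|$ for every basic $y$, where $\widetilde D^*$ is the formal adjoint. So the set is effectively compact in $L^2_{\rm loc}$.

If $\widetilde D$ is injective, the set is empty for small $c$. If the set is empty, (3) gives $\|x\|_{L^2_1}\le C(1+1/c)\|\widetilde Dx\|_{L^2}$. Applying this test to $\widetilde D$ and $\widetilde D^*$ semi-decides invertibility and bounds the inverse. For $\Delta_A$, apply the test to $d_A$. Invertible borderings by basic sections exist, so a search proves (b).

*Hölder bounds.* On the cylinder, conjugate $\widetilde D$ by the weight $\operatorname{sech}\tau(t-s)$. Give the finite-dimensional components the weight at $t=0$. Since $dV$ acts slice by slice, the operator changes by $O(\tau)$, uniformly in $s$. It therefore remains invertible for a computable $\tau>0$.

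Thus $\widetilde Dx=y$ has a unique solution in the weighted space whenever $y$ is bounded. The $L^2$ norm of $x$ near the slice $s$ is bounded by the weighted norm of $y$. Interior estimates on nested slabs improve this successively to $L^4$, $L^8$, $C^{0,1/2}$ and $C^{2,1/2}$, because $dV$ is bounded on each space. On a closed manifold only this last step is needed. The argument for $\Delta_A$ is the same.

These estimates show that $\widetilde D^{-1}$ preserves decay at infinity. For computable smooth $y$ with compact support, we compute $\widetilde D^{-1}y$ by searching for basic $x$ with $\|\widetilde Dx-y\|_{C^2}$ small.

*Orientations.* After adding identity blocks, the two borderings in (c) have the same size. Write them as $\widetilde D$ and $\widetilde D'=\widetilde D+R$. The operator $R$ factors through $L^2_1\to L^2(N)$ for a compact slab $N$. Averaging over small cells gives a computable finite-rank operator $R_0$ with $\|R-R_0\|<\|\widetilde D'^{-1}\|^{-1}$. The orientations agree exactly when $\det(1+\widetilde D^{-1}R_0)>0$. This is a computable non-zero determinant of finite size.

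*General borderings.* After adding identity blocks, an arbitrary bordering is $\widetilde D+R$, with $\widetilde D$ smooth and invertible and $R$ of finite rank. Its invertibility, inverse and orientation are read off from the computable finite matrix representing $1+\widetilde D^{-1}R$. ∎

The bounds are stable in the following sense. Suppose $A_n\to A$ uniformly with all derivatives, with fixed ends and convergent borders of fixed support, and suppose the limiting operator is invertible. Then the same $c$ and the same auxiliary smooth border work for all large $n$. So the tests verify a bound independent of $n$.

### 3.3 Certificates

We consider three problems.

* **(P1)** Critical points of $\mathcal L$ on $Y$.
* **(P2)** Solutions of (1) on $\mathbb R\times Y$ between given computable irreducible nondegenerate critical points $\alpha$ and $\beta$, subject to one scalar condition $\ell(A)=0$.
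* **(P3)** Pairs $(A,v)$, where $A$ solves (1) on $X$ and $v$ lies in a compact manifold $Q$, subject to finitely many conditions $\sigma(A,v)=0$.

The maps $\ell$ and $\sigma$ are defined in (4) and (6). They depend only on the restriction of $A$ to a fixed compact slab. Their zero sets are invariant under gauge transformations homotopic to the identity. They are $C^2$ in $A\in C^{2,1/2}$ and in $v$, with computable bounds. Their derivatives in $A$ are computable functionals on $C^0$.

A *candidate* is a basic connection $A_0$, together with a basic point $v_0$ in (P3). In (P2), it is the sum of a basic compactly supported form and a fixed interpolation $A_{\alpha\beta}$, equal to $\alpha$ for $t\le-1$ and to $\beta$ for $t\ge1$. With $A=A_0+a$, and in coordinates near $v_0$, define $\Phi$ in the three cases by
$$\big(d_{A_0}^*a,\ d_A\xi+*(F_A+V(A))\big),\qquad
\big(d_{A_0}^*a,\ (F_A+V(A))^+,\ \ell(A)\big),\qquad
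\big(d_{A_0}^*a,\ F_A^+,\ \sigma(A,v)\big).$$
In the first case $d_A\xi$ is orthogonal to the gradient of $\mathcal L$, so a zero of $\Phi$ gives a critical point. In every case $d\Phi(0)$ is a bordering. A solution is *nondegenerate* if the corresponding bordering at that solution is invertible.

**Proposition 3.2.** *Suppose the inverses of $d\Phi(0)$ and $\Delta_{A_0}$, and the $C^3$ norm of $A_0$, are bounded by $\Lambda$. From $\Lambda$ one can compute $C$ and $\delta>0$ such that the following hold whenever $\varepsilon=\|\Phi(0)\|_{C^2}<\delta$.*

1. *There is a solution within $C\varepsilon$ of the candidate in $C^2$. In (P2) its limits are $\alpha$ and $\beta$.*
2. *Every solution within $\delta$ of the candidate in $C^3$ is gauge equivalent to it.*
3. *It is nondegenerate, and its bordering defines the same orientation as $d\Phi(0)$.*

*Proof.* Regard $\Phi$ as a map $C^{2,1/2}\to C^{1,1/2}$. We have a computable estimate $\|d\Phi(x)-d\Phi(0)\|\le C_1\|x\|$ for $\|x\|\le1$, and we may assume $\Lambda,C_1\ge1$. The map
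$$x\mapsto x-d\Phi(0)^{-1}\Phi(x)$$
is a contraction on the ball of radius $r=1/(4\Lambda C_1)$. It preserves this ball when $\Lambda\|\Phi(0)\|\le r/2$. In (P2) it also preserves decay at infinity, since $\Phi(0)$ has compact support. This proves item 1, with uniqueness of the zero in the ball.

For item 2, apply the same argument to the map $\chi\mapsto d_{A_0}^*(e^\chi\cdot A-A_0)$ from $C^{3,1/2}$ to $C^{1,1/2}$. Its derivative differs from $-\Delta_{A_0}$ by $O(\|\chi\|+\|A-A_0\|)$. So for a computable $\delta$, any $A$ within $\delta$ of $A_0$ can be moved into the Coulomb slice and into the ball of radius $r$. Uniqueness in that ball gives item 2.

The bordering at the solution differs from $d\Phi(0)$ by $O(\varepsilon)$, through relatively compact terms. For small $\delta$, the segment between them consists of injective operators of index zero. This gives item 3. ∎

We call a candidate that satisfies these hypotheses a *certificate of radius $\delta$*. Certificates can be enumerated. By the stability of the bounds, every irreducible nondegenerate solution is a limit of certificates with $\varepsilon\to0$ and radius bounded below. In (P2) this uses a gauge in which the solution converges exponentially at both ends.

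In (P1) the certified solution is itself computable and smooth. Indeed, a point $x$ of the contraction ball is within $2\Lambda\|\Phi(x)\|$ of the zero, and elliptic estimates bound the higher derivatives.

## 4. Effective Uhlenbeck compactness

We now construct an effectively compact space that contains every solution of bounded energy, however concentrated.

### 4.1 Configurations

Let $W$ be an open slab. Consider the geodesic balls $B$ of a fixed computable metric that have a basic centre, a rational radius at most $r_0$, and $\overline{2B}\subset W$. Trivialize $\det E$ over each of them. We use two theorems of Uhlenbeck [U82, U85], each followed by elliptic regularity for $d^*+d^+$. See also [DK, §§2.3, 4.4] and, for holonomy perturbations, [Kr, §3].

**(U1)** There are computable constants $r_0$, $\varepsilon_0<1/2$ and $R_B$ with the following property. A solution of (1) with $\int_{2B}e_A<\varepsilon_0$ has a trivialization over $B$, compatible with that of $\det E$, in which its trace-free connection form satisfies
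$$d^*a_B=0,\qquad \|a_B\|_{L^8_1(B)}\le R_B.$$
Here $d^*$ is taken in normal coordinates with the Euclidean metric. The equation enters only through the uniform bound on $F_A^+$.

**(U2)** An $L^8_{1,\rm loc}$ connection on a punctured ball, with $F\in L^2$ and $F^+\in L^\infty$, extends in a suitable gauge to an $L^8_{1,\rm loc}$ connection on the ball.

By (U1), the forms $a_B$ obey computable $C^{0,1/2}$ bounds. The transition functions $g_{BB'}$ then obey computable Lipschitz bounds. We extend each of them to a matrix-valued Lipschitz function on $\overline B$.

**Definition 4.1.** A *configuration* consists of a positive measure $\nu$ on $W$ of mass at most $\kappa$, and of families $(a_B)$ and $(g_{BB'})$ obeying these Hölder and Lipschitz bounds. Call $B$ *good* if $\nu(\overline{2B})<\varepsilon_0$. We impose three conditions.

1. On a good ball, $d^*a_B=0$ and $\|a_B\|_{L^8_1}\le R_B$.
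2. On overlaps of good balls, the $g_{BB'}$ are unitary with the prescribed determinants, satisfy the cocycle condition, and intertwine the local connections. They thus define a connection $A$ on the union of the good balls.
3. Equation (1) and the inequality $e_A\le\nu$ hold on every good ball if $Z=X$. On the cylinder, they hold in the interior of every compact slab covered by finitely many good balls.

Write $\mathcal P(W,\kappa)$ for the space of configurations. A point lying in no good ball is *bad*. The bad points are the finitely many atoms of $\nu$ of mass at least $\varepsilon_0$.

The last condition is stated on slabs because $V$ is not local in $Y$.

**Proposition 4.2.** *The space $\mathcal P(W,\kappa)$ is effectively compact. Every solution on $W$ of energy at most $\kappa$ is represented by a configuration with $\nu=e_A$. Conversely, every configuration determines a smooth solution on $W$, on a bundle with the same determinant, and this solution satisfies $e_A\le\nu$.*

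*Proof.* The data range over a product of effectively compact sets, and goodness is an open condition.

The Sobolev bounds, the differential equations and the intertwining relations can be tested against basic test forms, after integration by parts. They become closed conditions on the uniform data. On a slab covered by good balls, parallel transports are computable from these data, and so is $V(A)$. It suffices to use slabs with rational ends.

For $G=F_A+V(A)$ and a test function $\phi\ge0$ supported in a good ball, within such a slab on the cylinder,
$$\int\phi|G|^2=\sup_\eta\int\phi\,\big(2\langle G,\eta\rangle-|\eta|^2\big),$$
where $\eta$ runs over basic forms. Hence $e_A\le\nu$ is also a list of closed conditions. This proves effective compactness.

Given a solution, choose the gauges of (U1) on the good balls, and zero data elsewhere.

Given a configuration, condition 3 holds away from finitely many points or slices, hence almost everywhere. So (U2) extends $A$ across the bad points. The extension solves (1), and is smooth in a suitable gauge by elliptic regularity. ∎

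### 4.2 Recognizing nearby connections

Let $N\subset W$ be a compact slab, and let $A_0$ be a computable connection on $E|_N$. Let $O(N,A_0,\delta)$ be the set of configurations that have no bad point in $N$ and satisfy
$$\|h\cdot A-A_0\|_{C^3(N)}<\delta$$
for some determinant-one isomorphism $h$ from their bundle to $E|_N$.

**Lemma 4.3.** *The set $O(N,A_0,\delta)$ is effectively open in $\mathcal P(W,\kappa)$.*

*Proof.* Search for finitely many good balls whose halves cover a slightly larger slab. They exist exactly when $N$ contains no bad point.

On these balls, the Coulomb condition and (1) form an elliptic system. A $C^{k,1/2}$ bound on all the $a_B$ bounds the transition functions, and then bounds $V(A)$ in $C^{k,1/2}$. This gives a $C^{k+1,1/2}$ bound on slightly smaller balls and slabs. So every derivative of the local data is computable on the half balls, over $N$.

Choose basic determinant-one isomorphisms $h_B$ from the local trivializations to $E$, and a partition of unity $\phi_B$. The determinant-one isometries between two fibres form the unit sphere of a real 4-dimensional vector space. So if $\sum\phi_Bh_B$ vanishes nowhere, it can be normalized to an isomorphism $h$. Then $h\cdot A$ is computable in $C^3$, and we test the strict inequality.

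Every isomorphism is approximated in $C^4$ by isomorphisms of this form. The search therefore succeeds exactly on $O(N,A_0,\delta)$. ∎

### 4.3 Complete lists

**Proposition 4.4.** *Suppose one of the problems (P1)–(P3) has finitely many solutions up to gauge, all irreducible and nondegenerate. Suppose we are given:*

* *an effectively compact set $\mathcal K$ whose points represent exactly these solutions;*
* *for each certificate of radius $\delta$, an effectively open set $U\subset\mathcal K$. Up to gauge and in $C^3$, its points lie within $\delta$ of the certificate, and it contains all points within $\delta/C$. Here $C$ is independent of the certificate.*

*Then one can compute a list containing exactly one certificate for each solution.*

*Proof.* Search for a finite list of certificates that passes two tests.

First, the sets $U$ must cover $\mathcal K$. Second, any two certificates must be distinguished, either by the parameter $v$ or by the trace of the holonomy around a basic loop. The difference must exceed the error allowed by Proposition 3.2(1).

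Both tests are semi-decidable. By Proposition 3.2(2), the first shows that no solution is missed. The second shows that none is repeated.

Holonomy traces separate gauge orbits, because a unitary representation is determined by its character. So sufficiently accurate certificates for the actual solutions pass both tests, and the search terminates. ∎

For (P1) and (P3), Lemma 4.3 supplies the sets $U$. In (P1) we apply it to the pulled-back connection on a slab.

## 5. Instanton homology

We prove Theorem 1.1. The main remaining step is a computable bound on the length of trajectories of index one.

### 5.1 Perturbations

Fix a computable metric on $Y$. We take $\Omega$ to be a ball in the space of perturbations, with radius chosen as follows.

If $w$ is odd on an integral 2-cycle $S$, a reducible connection has $\sup|F_A|\ge\pi/\operatorname{Area}(S)$. We require $\sup|V|$ to be smaller than this. Then no critical point is reducible.

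If $Y$ is a homology sphere, let $\theta$ be the trivial connection. Lemma 3.1 gives a lower bound $\lambda$ for the gap of the unperturbed $K_\theta$ on the complement of the constants. We require $\|dV\|_{L^2\to L^2}<\lambda/2$. Then $\theta$ remains nondegenerate modulo constants throughout $\Omega$. A reducible critical point can be written $\theta+a$, with $a$ diagonal and coclosed. Since $V(\theta)=0$, it satisfies
$$\lambda\|a\|\le\|da\|=\|V(\theta+a)\|\le\tfrac\lambda2\|a\|,$$
so $a=0$.

These are the smallness conditions needed in the construction of $I_*(Y,w)$. For a dense set of *regular* $\pi\in\Omega$, the Floer complex is defined and computes $I_*(Y,w)$, and the following hold ([Fl], [Do02, Chapters 3–5], [KM11, §3]). If these references use larger weights than our $c_i$, their Banach space is dense in ours, which is all we need.

**(F1)** There are finitely many critical orbits, and they are nondegenerate. In a suitable gauge, a finite-energy solution on the cylinder converges exponentially, with all derivatives, to critical points.

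**(F2)** For a critical connection $\gamma$, let $i(\gamma)$ be the index of $\partial_t+K$ along a path from $\gamma$ to a fixed irreducible critical connection $\omega$. At a reducible end, replace $K$ by $K+\lambda/4$. A gauge transformation that adds $k$ to $\mathcal L$ adds $8k$ to $i$. A non-constant solution from $\gamma$ to $\gamma'$ has $i(\gamma)>i(\gamma')$.

**(F3)** Between irreducible critical points with $i(\alpha)-i(\beta)=1$, there are finitely many solutions up to gauge and translation. For each of them $D_A$ is surjective.

**(F4)** A sequence of solutions of bounded energy on slabs $(-2,m_j+2)\times Y$ has a subsequence converging, up to gauge and translations and away from finitely many points, to a finite chain of solutions with matching limits. The energy of the chain is at most the lower limit of the energies. Its outer members are defined on half-cylinders, or it has a single member defined on a finite slab.

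By Lemma 2.1, we may assume that we have a name of a regular $\pi$.

### 5.2 Generators

The points of $\mathcal P((-2,2)\times Y,0)$ represent exactly the critical orbits.

For a homology sphere, first compute a radius within which $\theta$ is the only critical orbit. The proof of Proposition 3.2(2) does this, with 0-forms taken orthogonal to the constants. Remove the corresponding open set $O$. Proposition 4.4 then lists the irreducible critical orbits. If there are none, the homology is zero.

Choose computable smooth representatives $\gamma_j$ of all the critical orbits, including $\theta$ when it is present. Find by search a gauge transformation $u$ that adds one to $\mathcal L$. We call the connections $u^k\gamma_j$ *lifts*. Their values of $\mathcal L$ are computable, and so are their indices, by Lemma 3.1(b).

Using holonomy traces, compute $\delta_0>0$ such that no connection on $Y$ is, up to gauge, within $2\delta_0$ of two different $\gamma_j$. Decrease $\delta_0$ so that $\mathcal L$ varies by less than $1/10$ on the $C^3$ ball of radius $\delta_0$ about each $\gamma_j$.

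**Lemma 5.1.** *For $0<\delta\le\delta_0$ one can compute $\varepsilon(\delta)\in(0,1/10)$ such that every configuration on $(-2,2)\times Y$ of mass at most $\varepsilon(\delta)$ lies in some $O([-1,1]\times Y,\gamma_j,\delta)$.*

*Proof.* The configurations of mass at most $\varepsilon$ outside these open sets form an effectively compact set. These sets decrease as $\varepsilon\to0$, and their intersection is empty. So one of them is empty, and we find it by search. ∎

Call an integer $n$ *$\eta$-quiet* if the mass on $(n-2,n+2)\times Y$ is at most $\eta$. For $\eta\le\varepsilon(\delta_0)$, it has a unique *orbit* $\gamma_j$, given by the lemma. Among configurations for which $n$ is $\eta$-quiet, having a given orbit is a closed condition: it says that the configuration lies in none of the other sets $O$. Adjacent quiet integers have the same orbit.

For a solution in a fixed gauge, the *label* of a quiet integer $n$ is the lift $\gamma$ of its orbit with $|\mathcal L(A_n)-\mathcal L(\gamma)|<1/10$.

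### 5.3 The length of a trajectory

Fix irreducible lifts with $i(\alpha)-i(\beta)=1$, and put $\kappa=\mathcal L(\alpha)-\mathcal L(\beta)$. They lie in different orbits. If $\kappa<\varepsilon(\delta_0)$ there is no trajectory between them, since every integer would be quiet. We can verify either this inequality or $\kappa>\varepsilon(\delta_0)/2$. So assume the latter.

**Proposition 5.2.** *For every $\tau>0$ one can compute $M$ such that each trajectory from $\alpha$ to $\beta$ has energy at most $\tau$ outside some slab of length $M$.*

*Proof.* For $j\ne k$, let $\kappa_{jk}$ be the largest value of $\mathcal L(\gamma)-\mathcal L(\gamma')$ over lifts $\gamma$ of $\gamma_j$ and $\gamma'$ of $\gamma_k$ with $i(\gamma)\le i(\gamma')$. This number is computable. By (F2), every chain of trajectories from the orbit $\gamma_j$ to the orbit $\gamma_k$ has energy at least $\kappa_{jk}+1$.

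For rational $\eta\le\varepsilon(\delta_0)$, choose an integer $M(\eta)>4\kappa/\eta+1$. Let $\mathcal Z(\eta)$ be the union, over $1\le m\le M(\eta)$ and $j\ne k$, of the sets of configurations on $(-2,m+2)\times Y$ such that:

* the mass is at most $\kappa_{jk}+1/2$;
* the integers $0$ and $m$ are $\eta$-quiet, with orbits $\gamma_j$ and $\gamma_k$.

This set is effectively compact.

It is empty for all small $\eta$. Otherwise, Proposition 4.2 gives a sequence of solutions with these properties, with $j$ and $k$ fixed and $\eta\to0$. Take the limiting chain in (F4). Its outer members have zero energy on the two end slabs, so they extend by constants to complete trajectories. This is a chain from $\gamma_j$ to $\gamma_k$ of energy at most $\kappa_{jk}+1/2$, a contradiction.

We can therefore find $\eta$ with $\mathcal Z(\eta)=\emptyset$. By Lemma 5.1 we can also arrange that $|\mathcal L(A_n)-\mathcal L(\gamma)|\le\tau/2$ whenever $n$ is $\eta$-quiet with label $\gamma$.

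Let $A$ be a trajectory from $\alpha$ to $\beta$. At most $4\kappa/\eta$ integers fail to be $\eta$-quiet. So successive $\eta$-quiet integers $n<n'$ satisfy $n'-n\le M(\eta)$. Suppose their labels $\gamma$ and $\gamma'$ differ. We claim that $i(\gamma)>i(\gamma')$.

If the labels lie in the same orbit, $\mathcal L(\gamma)-\mathcal L(\gamma')$ is a non-zero integer. By (2) it exceeds $-1/5$, so it is positive, and the claim follows from (F2).

If they lie in different orbits $\gamma_j$ and $\gamma_k$, and $i(\gamma)\le i(\gamma')$, then the energy on $(n-2,n'+2)\times Y$ is at most $\kappa_{jk}+1/5+2\eta$. This gives a point of $\mathcal Z(\eta)$, which is impossible.

So the index drops at each change of label. The total drop is one, so the label changes exactly once, from $\alpha$ at some $n$ to $\beta$ at the next quiet integer $n'$. By (2), the energy outside $[n,n']\times Y$ is at most $\tau$. ∎

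### 5.4 Listing the trajectories

Choose a bump function $\rho\ge0$ of integral one, supported in $(-1,1)$. Put
$$\ell(A)=\int\rho(t)\,\mathcal L(A_t)\,dt-\tfrac12\big(\mathcal L(\alpha)+\mathcal L(\beta)\big).\tag{4}$$
By unique continuation, $\mathcal L(A_t)$ is strictly decreasing along a non-constant trajectory. So exactly one translate of each trajectory satisfies $\ell=0$, and $d\ell$ is non-zero on the translation vector. By (F3), problem (P2) has finitely many solutions, all nondegenerate.

With $\chi(t)=\int_t^\infty\rho$, equation (2) turns the condition $\ell=0$ into $\int\chi\,e_A=\kappa/2$. If $\tau<\kappa/2$, the slab of Proposition 5.2 must then meet $[-1,1]\times Y$. Hence for every $\tau>0$ we can compute an integer $T(\tau)$ such that
$$\int_{|t|>T(\tau)}e_A\le\tau\quad\text{for every solution of (P2).}\tag{5}$$

Put $T=T(\varepsilon(\delta_0))$. Define $\mathcal K\subset\mathcal P(\mathbb R\times Y,\kappa)$ by the closed conditions
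$$\nu(\{|t|>T\})\le\varepsilon(\delta_0),\qquad \int\chi\,d\nu\le\kappa/2,\qquad\int(1-\chi)\,d\nu\le\kappa/2,$$
together with the condition that $-T-2$ and $T+2$ have the orbits of $\alpha$ and $\beta$ respectively.

Every solution of (P2) is represented in $\mathcal K$. Conversely, a point of $\mathcal K$ gives a trajectory between these two orbits, of energy $\kappa-m$ for an integer $m\ge0$. Its index is $1-8m$, so $m=0$ by (F2). Hence $\nu=e_A$ and $\int\chi\,e_A=\kappa/2$. Thus $\mathcal K$ represents exactly the solutions of (P2).

It remains to construct the sets $U$ of Proposition 4.4. Given a certificate $A_0$ and a small $\delta'>0$, choose an integer $T'\ge T(\varepsilon(\delta'))+2$ such that $A_0$ is constant for $|t|\ge T'-2$. Consider a point of
$$\mathcal K\cap O([-T',T']\times Y,A_0,\delta').$$
By (5) and Lemma 5.1, on each slab $[n-1,n+1]\times Y$ with $n\ge T'$ it has a gauge in which it is $O(\delta')$-close to $\beta$.

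On an overlap, two of these gauges differ by a transformation $h$ with $\|d_\beta h\|_{C^3}=O(\delta')$. We have a computable lower bound for $d_\beta$ on trace-free sections. Therefore $h$ is $O(\delta')$-close to $\pm1$ in $C^4$. Change the signs of the gauges successively, and cut off $\log h$ on each overlap. Do the same at the other end.

This gives a global gauge with $\|A-A_0\|_{C^3}<C\delta'$, where $C$ is computable from $\alpha$ and $\beta$. For a certificate of radius $\delta$, take $\delta'=\delta/C$. Proposition 4.4 now lists the solutions of (P2).

### 5.5 Signs, and proof of Theorem 1.1

We recall the sign rule ([Do02, §5.4], [KM11, §3.6]). For each irreducible lift $\alpha$, choose an orientation $o_\alpha$ of $\det D_{A_{\alpha\omega}}$. For a trajectory $A$ from $\alpha$ to $\beta$, translation orients $\det D_A$. Glue this orientation to $o_\beta$ and compare the result with $o_\alpha$. The resulting sign does not depend on the gauge used for $A$.

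Represent each $o_\alpha$ by an invertible smooth bordering. The bordering by $d\ell$ of a certificate for $A$ is smooth, and represents the translation orientation up to a universal sign.

Join this certificate to $A_{\beta\omega}$ by a constant neck of length $R$, keeping both borders. Use cut-off functions with $\chi_1^2+\chi_2^2=1$ and derivatives $O(1/R)$. The bounds on the two inverses give
$$\|x\|\le C\|\widetilde Dx\|+\frac CR\|x\|$$
with $C$ computable. So for every $R>2C$ the glued bordering, which has index zero, is invertible. It represents the glued orientation, up to the usual sign for reordering the finite-dimensional summands. Lemma 3.1(c) compares it with $o_\alpha$.

We have computed each matrix entry of the $\mathbb Z$-graded complex generated by the irreducible lifts. This complex is the 8-periodic lift of the Floer complex, and it has finite rank in each degree. Smith normal form gives its homology in eight consecutive degrees. For a homology sphere, $i(\theta)$ fixes the absolute grading. Lemma 2.1 completes the proof. ∎

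## 6. Donaldson invariants

We prove Theorem 1.2. There are no ends here, but the moduli spaces can bubble until they are cut down.

### 6.1 Reductions

Let $x$ be the point class, and let $e$ be the exceptional class of $\widehat X=X\#\overline{\mathbb{CP}}{}^2$. The blow-up formulas [FS96] include
$$D^w_{\widehat X}(z)=D^w_X(z),\qquad D^{w+e}_{\widehat X}(ez)=D_X^w(z),\qquad D^{w+e}_{\widehat X}(e^3z)=-D^w_X(xz).$$
So we may assume that $z=\Sigma_1\cdots\Sigma_d$ is a product of classes of embedded surfaces, and that $w$ is odd on an embedded sphere. There are then no flat connections.

The bundle $E$ is determined by
$$2d=8\kappa-3(1-b_1+b^+),\qquad \kappa=c_2(E)-w^2/4.$$
If no such bundle exists, or if $\kappa\le0$, the invariant is zero.

We may also assume that $E$ splits as a sum of line bundles. Replacing $w$ by $w+2y$ multiplies the invariant by $(-1)^{y^2}$. Since $b^+>0$, we can use this to arrange $c_2(E)\ge0$. Write $c_2(E)=n_1^2+\dots+n_4^2$ and blow up four more times, leaving $w$ unchanged. Then $E=L\oplus(\det E\otimes L^{-1})$, with $c_1(L)=\sum n_je_j$.

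### 6.2 Cutting down

Put the surfaces in general position. Choose connected open sets $U_i\supset\Sigma_i$ that carry all of $\pi_1(X)$, such that no point lies in three of the closures $\overline U_i$. Thin neighbourhoods of the surfaces with generic graphs attached will do.

For a generic metric, the moduli spaces $M_{\kappa-m}$, for $m\ge0$, are regular of dimension $2d-8m$. Their points are irreducible on every $U_i$. The invariant is the signed count of points of $M_\kappa\cap\mathcal V_1\cap\dots\cap\mathcal V_d$. Here $\mathcal V_i$ is a generic divisor, pulled back by restriction to $U_i$, that represents $\mu(\Sigma_i)=-\frac14p_1/[\Sigma_i]$. See [KM95, §2] for these facts.

We use representatives built from holonomy, in the manner of the dependency loci that represent the point class in [KM95]. For each $i$, enumerate a dense family of basic loops in $U_i$ with base points on $\Sigma_i$. Join each base point to the nearby points $y\in\Sigma_i$ by short geodesics. The trace-free part of the holonomy, multiplied by a bump function in $y$, gives equivariant sections
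$$h_{ik}(A,y)\in\mathfrak{sl}(E_y).$$
If $A$ is irreducible on $U_i$, these span $\mathfrak{sl}(E_y)$ at every $y$, by Burnside's theorem.

Put $Q=\prod_i(\Sigma_i\times\mathbb{CP}^1)$, and define $\sigma=(\sigma_1,\dots,\sigma_d)$ by
$$\sigma_i\big(A,y,[\zeta:\zeta']\big)=\sum_k(\zeta t_{ik}+\zeta't'_{ik})\,h_{ik}(A,y).\tag{6}$$
The complex coefficients $t,t'$ lie in a weighted $\ell^1$ space, with weights chosen as in Section 3.1. Each $\sigma_i$ adds four real unknowns and six real equations.

The parameter space $\Omega$ consists of these coefficients and of the smooth metrics in a small neighbourhood of a fixed computable metric. Call a parameter *regular* if the metric is generic as above, and every subfamily $(\sigma_i)_{i\in I}$ is transverse to zero over every $M_{\kappa-m}$. The spanning property and the Sard–Smale theorem show that regular parameters are dense. For them, the zero set in $M_{\kappa-m}\times\prod_{i\in I}(\Sigma_i\times\mathbb{CP}^1)$ has dimension
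$$2d-8m-2|I|.\tag{7}$$

**Lemma 6.1.** *For a regular parameter, (P3) has finitely many solutions. Their signed count is $4^dD_X^w(z)$.*

*Proof.* Choose the divisors $\mathcal V_i$ so that all mixed intersections with the zero sets of the $\sigma_i$ are transverse. Impose one condition of either kind for each index except $i$. The result is an oriented surface $S$ mapping to $M_\kappa$.

This surface is compact. An Uhlenbeck limit that loses charge $m\ge1$ has at most $m$ bubble points, so it keeps at least $d-1-2m$ of the conditions. It would lie in a space of dimension at most $2-4m<0$.

The divisor $\mathcal V_i$ meets $S$ in $\langle\mu(\Sigma_i),S\rangle$ points, counted with sign. On the other hand, $\sigma_i$ is a section of $\mathcal W\otimes\mathcal O(1)$ over $S\times\Sigma_i\times\mathbb{CP}^1$, where $\mathcal W$ is the complexified universal adjoint bundle. Its Euler number is
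$$\langle c_2(\mathcal W),S\times\Sigma_i\rangle=-\langle p_1,S\times\Sigma_i\rangle=4\langle\mu(\Sigma_i),S\rangle.$$
Replace the divisors one at a time. ∎

### 6.3 Listing the solutions

Definition 4.1 allows small atoms, which could release the constraints (6) at little cost in energy. We exclude them by one more closed condition.

For a ball $B$, let $\phi_B$ be a standard cut-off function equal to one on $\frac12B$ and supported in $B$. Let $\psi_B$ equal one on $\frac32B\setminus\frac13B$ and be supported in $2B\setminus\frac14B$. There is a universal $\varepsilon_1>0$ such that the measure $\nu=e_A$ of any anti-self-dual connection satisfies
$$\int\psi_B\,d\nu<\varepsilon_1\quad\Longrightarrow\quad\operatorname{dist}\Big(\int\phi_B\,d\nu,\ \mathbb Z\Big)\le\varepsilon_0/2.\tag{8}$$
Indeed, small energy on the annulus gives a gauge on the support of $d\phi_B$ in which the connection form is small [DK, §4.4]. By Chern–Weil theory, $\int\phi_Be_A$ then differs from an integer by the integral of $d\phi_B$ against a small Chern–Simons form.

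Define $\mathcal K\subset\mathcal P(X,\kappa)\times Q$ by two families of conditions:

* (8) holds for every $B$;
* $\sigma_i=0$ whenever finitely many good balls cover $\overline U_i$.

These conditions are closed, so $\mathcal K$ is effectively compact. Every solution of (P3) is represented in it.

Conversely, take a point of $\mathcal K$ with $p$ bad points. Apply (8) to balls shrinking to a bad point and containing it in $\frac14B$. This shows that its mass is at least $1-\varepsilon_0/2>3/4$. The extended connection therefore lies in $M_{\kappa-m}$, for an integer $m\ge3p/4$.

It satisfies at least $d-2p$ of the constraints. By (7),
$$0\le4p-8m\le-2p.$$
Hence $p=m=0$. So $\mathcal K$ represents exactly the solutions of (P3), and Proposition 4.4 lists them.

### 6.4 Signs, and proof of Theorem 1.2

Take a computable connection that preserves the splitting of $E$. Its operator is the sum of a complex-linear operator and the untwisted operator $d^*\oplus d^+$. Find an invertible complex-linear bordering of the first summand.

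For the second, represent the homology orientation by computable closed forms. Choose 1-forms $\xi_j$ giving a basis of $H^1(X;\mathbb R)$, and 2-forms $\eta_k$ giving a basis of a maximal positive subspace of $H^2(X;\mathbb R)$. The bordering
$$(a,c,s)\longmapsto\Big(d^*a+c,\ \ d^+a+\sum_k s_k\eta_k^+,\ \ (\langle a,\xi_j\rangle)_j\Big)$$
is invertible. It represents the homology orientation, up to a conventional sign that depends only on $b_1$ and $b^+$.

The sum of the two borderings gives the orientation associated with the splitting. By [Do87, Proposition 3.25], this differs from the orientation defining $D_X^w$ by $(-1)^{c_1(L)^2}$.

The sign of a solution of (P3) is obtained by comparing its bordering with this orientation. Proposition 3.2(3) and Lemma 3.1(c) compute it. Add the signs and divide by $4^d$. By Lemma 6.1 the result is $D^w_X(z)$, and Lemma 2.1 completes the proof. ∎

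## 7. Prospects

**Running time.** The searches terminate by compactness and transversality, and these give no estimate of their length. It remains open to find a complexity bound, or a combinatorial model comparable to nice Heegaard diagrams.

**The group $HSI$.** Corollary 1.3 concerns the Wehrheim–Woodward group. The Manolescu–Woodward group studied in [Ca] is not treated here. The same plan would require an effective form of Gromov compactness, and a computable almost complex structure near the compactifying divisor.

**Further structure.** Cobordism maps, equivariant theories and singular instantons lead to similar counts. The equivariant theories would need a version of Proposition 3.2 with reducible ends.
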